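\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}
\newtheorem{theo}{Theorem}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{example}[theo]{Example}
\newtheorem{problem}[theo]{Problem}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\calO}{{\mathcal{O}}}
\newcommand{\calS}{{\mathcal{S}}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title[Whitney and Zariski equisingularity]{Whitney equisingular families which are not Zariski equisingular in any coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Whitney conditions do not imply Zariski equisingularity, even when arbitrary non-generic and non-linear coordinates are allowed. For every $n\geq 3$ we construct a $\mu^*$-constant family of isolated hypersurface singularities in $\CC^n$ for which no projection has a topologically trivial discriminant. For surfaces we prove more: two members of a $\mu^*$-constant family need not be connected by any chain of Zariski equisingular families. We also construct, for every $n\geq 3$, a $\mu$-constant family with no $\mu$-constant section by smooth hypersurfaces.
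\end{abstract}

\maketitle

\section{Introduction}

This paper compares Zariski's original notion of equisingularity with the topological and differential ones.

Let $X\subset(\CC^N,0)$ be a reduced hypersurface germ and $W\subset X$ a smooth germ. A submersion $\pi:(\CC^N,0)\to(\CC^{N-1},0)$ is a {\em permissible projection} if it is finite on $X$ and an immersion on $W$. Its {\em discriminant} $\Delta_\pi$ is the reduced hypersurface over which $\pi|_X$ has fewer than the generic number of preimages. Following~\cite{Z71}, we say that $X$ is {\em Zariski equisingular} along $W$ if $X$ is smooth, or if there is a permissible $\pi$ such that $\Delta_\pi$ contains $\pi(W)$ and is Zariski equisingular along it. No genericity is required of $\pi$. We say that $X$ is {\em topologically trivial} along $W$ if the triple $(\CC^N,X,W)$ is homeomorphic, as a germ, to a product $(\CC^{N-m},X_0,\{0\})\times\CC^m$.

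For a holomorphic family of reduced germs $f_t:(\CC^n,0)\to(\CC,0)$, with $t$ in a manifold $T$, we take $X=\{(x,t):f_t(x)=0\}$ and $W=\{0\}\times T$. We speak of a {\em Zariski equisingular family} if $X$ is Zariski equisingular at every point of $W$, by means of projections which preserve $t$.

In 1971 Zariski asked how his notion is related to topological triviality and to the Whitney conditions~\cite{Z71}. One direction has long been understood. Varchenko~\cite{Va} proved that Zariski equisingularity implies topological triviality, and Speder~\cite{Sp} proved that it implies the Whitney conditions if the projections are generic. For families of plane curves the converses hold as well~\cite{Z65}.

In higher dimension the converses were disproved {\em for generic projections} by Brian\c{c}on and Speder~\cite{BS1,BS2}, with the families
\[z^5+ty^6z+y^7x+x^{15}\qquad\text{and}\qquad z^3+tx^4z+y^6+x^6 .\]
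The first has constant Milnor number and violates the Whitney conditions. The second satisfies them, but its generic discriminant is not equisingular. Generic projections of surfaces were then studied by Brian\c{c}on and Henry~\cite{BH}, and recently by Parusi\'nski and P\u{a}unescu~\cite{PP}; see~\cite{Li,Pa} for surveys.

Both families are nevertheless Zariski equisingular in the sense above. Project the first along the $x$-axis and the second along the $y$-axis. The discriminants are $y^{105}+c\,(z^5+ty^6z)^{14}=0$, with $c\neq0$, and $z^3+tx^4z+x^6=0$, and both are equisingular. So the following question remains, and to our knowledge it has not been answered before: {\em is every Whitney equisingular family, or even every $\mu$-constant family, Zariski equisingular in suitable coordinates?} A positive answer would have reduced the topological triviality of $\mu$-constant families (see~\cite{LR,Ti} for $n\neq3$ and the preprint~\cite{OA} for $n=3$) to Varchenko's theorem.

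We answer it negatively for every $n\geq3$. Recall that the sequence $\mu^*$ consists of the Milnor numbers of the general linear sections of all dimensions, and that its constancy implies the Whitney conditions~\cite{Te}.\\

\noindent\textbf{Theorem A}. (See Theorem~\ref{main} and Example~\ref{explicit}.)
{\em For every $n\geq3$ there is a one-parameter family of isolated hypersurface singularities in $\CC^n$ such that
\begin{enumerate}[(i)]
\item it is $\mu^*$-constant and has a simultaneous embedded resolution;
\item there is no permissible projection $\pi$ for which $\Delta_\pi$ is topologically trivial along $\pi(W)$.
\end{enumerate}
In particular $X$ is not Zariski equisingular along $W$. For $n=3$ one can take}
\[f_t=x^{20}+y^{15}+z^{12}+t\,(xy^{13}z+x^2yz^{10}).\]

One might still hope to pass from $f_0$ to $f_t$ through several Zariski equisingular families, each with its own coordinates. This would be enough to compare their topological types. For surfaces we show that this too is impossible in general.\\

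\noindent\textbf{Theorem B}. (See Theorem~\ref{chain}.)
{\em There is a $\mu^*$-constant family of isolated surface singularities $X_t\subset(\CC^3,0)$ such that, for small $t\neq0$, the germs $X_0$ and $X_t$ are not connected by any finite chain of Zariski equisingular families.}\\

Sections give another way of arguing by induction on the dimension. The Milnor number of the general plane section jumps in the first Brian\c{c}on--Speder family, but that of the section $z=0$ is constant. Such special sections need not exist either.\\

\noindent\textbf{Theorem C}. (See Theorem~\ref{sections}.)
{\em For every $n\geq3$ there is a $\mu$-constant family $f_t:(\CC^n,0)\to(\CC,0)$ such that $\mu(f_t|_{H_t})$ is non-constant for every holomorphic family $H_t$ of smooth hypersurface germs through the origin.}\\

In each case infinitely many coordinate systems have to be controlled at once. For Theorems A and C we use distinct weights which differ by a factor less than $2$. Every non-vanishing vector field then has a coordinate vector field as its leading term, and only $n$ cases remain. For Theorem B we find an exceptional curve which is met at the same points by the polar curves of {\em all} projections.

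Section~2 contains the facts about weights. In Section~3 we give a numerical obstruction to the topological triviality of a discriminant. Theorems A, C and B are proved in Sections 4, 5 and 6 respectively. Section~6 is independent of the others.

\section{Balanced weights}

\noindent\textbf{Setting and notation}. Let $n\geq3$. We give the variables $x_1,\dots,x_n$ positive integer weights which are {\em balanced}, meaning that
\[w_1<w_2<\dots<w_n<2w_1 .\]
This forces $w_1\geq n$. We write $\ord$ for the weighted order, $S_d$ for the space of weighted homogeneous polynomials of degree $d$, and $\partial_j$ for $\partial/\partial x_j$. The weights define an action of $\CC^*$ on $\CC^n$.

Pairwise coprime balanced weights exist for every $n$. For instance, take $w_i=1+(n+i)\,n!$. A prime dividing two of these divides their difference, so it is at most $n$, and no such prime divides $w_i$.

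The first lemma is well known, and holds for any positive weights.

\begin{lema}\label{bezout}
Let $g_1,\dots,g_n\in\calO_{\CC^n,0}$ satisfy $\ord g_k\geq e_k>0$, and let $g_k^0$ be the part of $g_k$ of degree $e_k$. Then
\[\dim_\CC\calO_{\CC^n,0}/(g_1,\dots,g_n)\geq\frac{e_1\cdots e_n}{w_1\cdots w_n},\]
with equality if and only if the origin is the only common zero of $g_1^0,\dots,g_n^0$.
\end{lema}
\begin{proof}
The substitution $x_i\mapsto x_i^{w_i}$ multiplies the left hand side by $w_1\cdots w_n$, and turns weighted degrees into ordinary ones. Now the local intersection number of $n$ hypersurfaces is at least the product of their multiplicities, with equality exactly when their tangent cones meet only at the origin (\cite{Fu}, Corollary~12.4). If some $g_k^0$ is zero, or if the intersection is not isolated, then the inequality is strict and the $g_k^0$ have a non-trivial common zero.
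\end{proof}

\begin{lema}\label{leading}
Let $f\in\calO_{\CC^n,0}$ have order at least $d$, and let $f^0$ be its part of degree~$d$.
\begin{enumerate}[(a)]
\item Let $\xi=\sum\xi_i\partial_i$ be a holomorphic vector field with $\xi(0)\neq0$, and let $j$ be the largest index with $\xi_j(0)\neq0$. Then $\xi^kf$ has order at least $d-kw_j$, and its part of that degree is $\xi_j(0)^k\,\partial_j^kf^0$.
\item Let $H=\{h=0\}$, where $h(0)=0$ and $dh(0)\neq0$, and let $i$ be the smallest index with $\partial_ih(0)\neq0$. In the coordinates $(x_k)_{k\neq i}$ on $H$, the restriction $f|_H$ has order at least $d$, and its part of degree $d$ is $f^0|_{x_i=0}$.
\end{enumerate}
\end{lema}
\begin{proof}
(a) Consider the terms of $\xi-\xi_j(0)\partial_j$. Those with constant coefficient are multiples of $\partial_i$ with $i<j$, and they lower the degree by $w_i<w_j$. The others lower it by at most $w_n-w_1<w_1\leq w_j$. The claim follows by induction on $k$.

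(b) The germ $H$ is a graph $x_i=\varphi$. The linear part of $\varphi$ involves only variables $x_k$ with $k>i$, and its other terms have degree at least $2w_1$. Hence $\ord\varphi>w_i$.
\end{proof}

\section{An obstruction to the triviality of the discriminant}

\noindent\textbf{Setting}. Let $F(x,t)$ be a reduced germ on $(\CC^n\times\CC^m,0)$ which vanishes on $W=\{0\}\times\CC^m$, and assume that $X=\{F=0\}$ is normal. Let $\pi(x,t)=(\pi_t(x),t)$ be a permissible projection. Choose a vector field $\xi=\sum\xi_i(x,t)\partial_i$ which spans $\ker d\pi$. Write $F_t=F(\cdot,t)$ and
\[\nu(t):=\dim_\CC\calO_{\CC^n,0}/(F_t,\xi F_t,\dots,\xi^{n-1}F_t).\]

For $n=3$ and generic $\pi$ this is the classical number of vanishing cusps, which is one of the invariants used in~\cite{BH}. We need it for arbitrary projections.

\begin{prop}\label{obstruction}
Suppose that $\nu(t)$ takes a constant finite value $\nu$ on a dense open subset $T^\circ$ of a neighbourhood of $0\in\CC^m$. If $\Delta_\pi$ is topologically trivial along $\pi(W)$, then $\nu(0)=\nu$.
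\end{prop}
\begin{proof}
Choose a finite representative $\pi:X\to B$, of degree $e$, with $\pi^{-1}(0)=\{0\}$. The local degree of $\pi$ at a point of $X$ is the order of vanishing of $F$ along the integral curve of $\xi$ through that point. Thus
\[Z:=\{F=\xi F=\dots=\xi^{n-1}F=0\}\]
is the set of points of local degree at least $n$. For $y\in B$ let $\lambda(y)$ be the partition of $e$ formed by the local degrees at the points of $\pi^{-1}(y)$.

\textbf{Step 1}: the partition $\lambda$ can be read from the unramified covering over $B\setminus\Delta_\pi$. Let $U$ be a sufficiently small connected open neighbourhood of $y$. Since $\pi$ is finite and open, each connected component of $\pi^{-1}(U)$ contains exactly one point of $\pi^{-1}(y)$. Since $X$ is normal, such a component remains connected when $\pi^{-1}(\Delta_\pi)$ is removed. Hence $\lambda(y)$ lists the degrees of the connected components of the covering over $U\setminus\Delta_\pi$.

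\textbf{Step 2}: use the trivialisation to identify a neighbourhood of $0$ in $B$ with a product of balls $B_0\times D$, so that $\Delta_\pi=\Delta_0\times D$ and $\pi(W)=\{0\}\times D$. Every covering of $(B_0\setminus\Delta_0)\times D$ is the product of $D$ with a covering of $B_0\setminus\Delta_0$. By Step~1, $\lambda(b,\tau)$ does not depend on $\tau\in D$. This has two consequences:
\begin{enumerate}
\item each point of $\pi(W)$ has a single preimage, so that $\pi^{-1}(\pi(W))=W$;
\item $\pi(Z)=Z_0\times D$ for some subset $Z_0\subset B_0$.
\end{enumerate}

\textbf{Step 3}: take $t_1\in T^\circ$ close to $0$. Since $\nu(t)$ is finite and constant near $t_1$, conservation of number shows that $Z\subset W$ near $(0,t_1)$. By (1) and the properness of $\pi$, we get $\pi(Z)\subset\pi(W)$ near $\pi(0,t_1)$. By (2) the same inclusion holds near the origin. Using (1) again, $Z\subset W$ near the origin. So, for all small $t$, the functions $F_t,\dots,\xi^{n-1}F_t$ have no common zero other than $x=0$ in a fixed ball. Conservation of number gives $\nu(0)=\nu$.
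\end{proof}

\section{Families with no trivial discriminant}

\subsection{A criterion}

\begin{definition}
A polynomial $f\in S_d$ is {\em $j$-generic} if the origin is the only common zero of $f,\partial_jf,\dots,\partial_j^{n-1}f$.
\end{definition}

This is a Zariski open condition on $f$, because weighted projective space is complete.

\begin{theo}\label{criterion}
Let the weights be balanced and $d\geq nw_n$. Let $f_t\in S_d$ depend holomorphically on $t\in(\CC^m,0)$, and let $f_0$ have an isolated singularity. Suppose that $f_0$ is not $j$-generic for any $j$, and that there are arbitrarily small $t$ for which $f_t$ is $j$-generic for all $j$. Then there is no permissible projection $\pi$ of $X=\{f_t(x)=0\}$ for which $\Delta_\pi$ is topologically trivial along $\pi(W)$.
\end{theo}
\begin{proof}
The singular locus of the hypersurface $X$ is $W$. It has codimension $n-1\geq2$ in $X$, so $X$ is normal.

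Let $\pi$ be permissible; we do not assume that it preserves $t$. Since $\pi|_W$ is an immersion, there are coordinates $(y,\tau)$ on the target in which $\pi(0,t)=(0,t)$. Put $t'=\tau\circ\pi$. The components of $t'-t$ belong to the ideal $(x_1,\dots,x_n)$. Therefore $(x,t')$ is a coordinate system, and in it the equation of $X$ is
\[F(x,t')=f_{t'}(x)+(\text{terms of degree greater than $d$ in $x$}).\]
Writing $t$ for $t'$, we are in the setting of Section~3.

Define
\[\beta_j:=\frac{d\,(d-w_j)\cdots(d-(n-1)w_j)}{w_1\cdots w_n},\]
so that $\beta_1>\dots>\beta_n>0$. Let $j$ be the largest index with $\xi_j(0,0)\neq0$, and let $j'$ be the largest index for which $\xi_{j'}(0,t)$ is not identically zero. Then $j'\geq j$.

For $t$ outside a proper analytic subset, $\xi_{j'}(0,t)\neq0$ and $f_t$ is $j'$-generic. For such $t$, Lemmas~\ref{bezout} and~\ref{leading}(a) give $\nu(t)=\beta_{j'}$. Since $f_0$ is not $j$-generic, the same lemmas give
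\[\nu(0)>\beta_j\geq\beta_{j'},\]
where $\nu(0)$ may be infinite. Now apply Proposition~\ref{obstruction}.
\end{proof}

\subsection{Construction}
Assume now that the weights are balanced and pairwise coprime, and that $d$ is a positive multiple of $w_1\cdots w_n$. Put $a_i=d/w_i$; note that $a_i\geq n$. For $p\neq q$, every integer greater than or equal to $w_pw_q$ is the degree of a monomial in $x_p$ and $x_q$.

\begin{lema}\label{generic}
A general element of $S_d$ is $j$-generic for all $j$.
\end{lema}
\begin{proof}
Fix $j$, and let $P\neq0$ be a point with exactly $s$ non-zero coordinates. We claim that the linear map
\[S_d\to\CC^n,\qquad f\mapsto\big(f(P),\partial_jf(P),\dots,\partial_j^{n-1}f(P)\big)\]
has rank at least $s$.

Suppose first that two coordinates $x_p,x_q$ with $p,q\neq j$ are non-zero at $P$. As $w_pw_q\geq n(n+1)$ and $w_j\geq3$, for $0\leq k<n$ we have
\[d-kw_j\geq w_j(w_pw_q-n+1)\geq w_pw_q .\]
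So $S_d$ contains a monomial $x_j^k\,m_k(x_p,x_q)$ for each such $k$. The images of these monomials form a triangular matrix with diagonal entries $k!\,m_k(P)\neq0$, and the rank is $n$.

Otherwise either $s=1$, or $s=2$ and the non-zero coordinates are $x_j$ and some $x_p$. In the first case a pure power shows that the rank is positive. In the second, $x_p^{a_p}$ and $x_j^{a_j}$ have independent images. This proves the claim.

It follows that the set of pairs $(P,f)$, with $P\neq0$ and $f$ in the kernel, has dimension at most $\dim S_d$. The non-empty fibres of its projection to $S_d$ are unions of $\CC^*$-orbits, so they have positive dimension. Hence the projection is not dominant.
\end{proof}

\begin{theo}\label{main}
Let $f_0=x_1^{a_1}+\dots+x_n^{a_n}$, let $f_1\in S_d$ be $j$-generic for all $j$, and put $f_t=(1-t)f_0+tf_1$. Near $t=0$ this family has properties (i) and (ii) of Theorem~A, and $X$ is not Zariski equisingular along $W$ at the origin.
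\end{theo}
\begin{proof}
For small $t$, the restriction of $f_t$ to every coordinate subspace has an isolated singularity. A general linear subspace of dimension $k$ is given by expressing $x_1,\dots,x_{n-k}$ as linear forms in the last $k$ variables, which have greater weights. So the restriction of $f_t$ to it equals $f_t|_{x_1=\dots=x_{n-k}=0}$ plus terms of higher degree. Lemma~\ref{bezout}, applied to the partial derivatives, gives
\[\mu^{(k)}(f_t)=\prod_{i>n-k}(a_i-1).\]
Thus $\mu^*$ is constant.

The Newton diagram of $f_t$ is a fixed simplex, and its face polynomials are the restrictions to the coordinate subspaces. So the $f_t$ are Newton non-degenerate. A non-degenerate $\mu$-constant deformation has a simultaneous embedded resolution~\cite{LMS}. This proves (i).

Since $a_j\geq n$, the polynomials $f_0,\partial_jf_0,\dots,\partial_j^{n-1}f_0$ all vanish on $\{x_j=f_0=0\}$, which has dimension $n-2\geq1$. Hence $f_0$ is not $j$-generic for any $j$. On the other hand, $f_t$ is $j$-generic for all $j$ except for finitely many $t$. So (ii) follows from Theorem~\ref{criterion}.

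Finally, if $X$ were Zariski equisingular along $W$, some $\Delta_\pi$ would be Zariski equisingular along $\pi(W)$. It would then be topologically trivial by Varchenko's theorem~\cite{Va}, contrary to (ii).
\end{proof}

\begin{example}\label{explicit}
Take the weights $(3,4,5)$ and $d=60$. The family
\[f_t=x^{20}+y^{15}+z^{12}+tg,\qquad g=xy^{13}z+x^2yz^{10},\]
satisfies the conclusions of Theorem~\ref{main}.
\end{example}
\begin{proof}
We only need to check that $f_t$ is $j$-generic for small $t\neq0$. Suppose not. Using the $\CC^*$-action, we find non-zero $t_k\to0$ and points $P_k$ on the unit sphere at which $f_{t_k}$, $\partial_jf_{t_k}$ and $\partial_j^2f_{t_k}$ vanish. A limit point $P$ satisfies $x_j=f_0=0$, so its other two coordinates are non-zero. The identity
\[(a_j-1)\partial_jf_t-x_j\partial_j^2f_t=t\big((a_j-1)\partial_jg-x_j\partial_j^2g\big)\]
gives $\partial_jg(P)=0$. But the restrictions $\partial_jg|_{x_j=0}$ are the monomials $y^{13}z$, $x^2z^{10}$ and $xy^{13}$. This is a contradiction.
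\end{proof}

\section{Smooth sections}

\begin{theo}\label{sections}
For every $n\geq3$ there is a $\mu$-constant family $f_t$ of weighted homogeneous polynomials in $n$ variables with the following property. If $h_t$ is a holomorphic family of germs with $h_t(0)=0$ and $dh_0(0)\neq0$, and $H_t=\{h_t=0\}$, then $\mu(f_t|_{H_t})<\mu(f_0|_{H_0})$ for small $t\neq0$.
\end{theo}
\begin{proof}
Take pairwise coprime balanced weights. Put $D=w_1\cdots w_n$, $d=2nD$ and $u_i=x_i^{D/w_i}$. Let $Q_j\in\PP^{n-1}$ be the point with $u_j=0$ and $u_i=1$ for $i\neq j$. Let $L\subset S_d$ be spanned by
\begin{enumerate}[(a)]
\item the forms of degree $2n$ in $u_1,\dots,u_n$ which are singular at all the $Q_j$;
\item the monomials of degree $d$ which are divisible by $x_1\cdots x_n$.
\end{enumerate}

The forms (a) include all products $(\ell_1\cdots\ell_n)^2$, with $\ell_j$ linear in $u$ and vanishing at $Q_j$. So the base locus of $L$ in $\CC^n\setminus\{0\}$ consists of the finitely many $\CC^*$-orbits lying over the $Q_j$. On an orbit over $Q_j$ only the coordinate $x_j$ vanishes. Since $d-\sum w_i\geq w_pw_q$ for any two indices $p,q\neq j$, some monomial (b) is linear in $x_j$, and its differential does not vanish on that orbit. Together with Bertini's theorem, this shows that a general $f_0\in L$ has an isolated singularity. On the other hand, $f_0|_{x_j=0}$ is the restriction of a form (a), so it is singular along the orbits over $Q_j$.

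Put $f_t=(1-t)f_0+t\sum x_i^{d/w_i}$. For small $t$ this family is $\mu$-constant by Lemma~\ref{bezout}. For small $t\neq0$ all the restrictions $f_t|_{x_i=0}$ have isolated singularities, since this Zariski open condition holds at $t=1$. The numbers
\[M_i:=\prod_{k\neq i}\Big(\frac d{w_k}-1\Big)\]
increase with $i$. Let $i(t)$ be the smallest index with $\partial_ih_t(0)\neq0$. Then $i(t)\leq i(0)$ for small $t$. For small $t\neq0$, Lemmas~\ref{bezout} and~\ref{leading}(b) give
\[\mu(f_t|_{H_t})=M_{i(t)}\leq M_{i(0)}<\mu(f_0|_{H_0}).\qedhere\]
\end{proof}

\section{Chains of Zariski equisingular families of surfaces}

In this section $X$ denotes a single surface germ in $(\CC^3,0)$. Two germs are {\em connected by a chain of Zariski equisingular families} if they are equivalent under the relation generated by analytic isomorphism and by membership in a Zariski equisingular family over a connected base.

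\subsection{The graph of a projection}
Let $X$ have an isolated singularity, and let $\pi:(\CC^3,0)\to(\CC^2,0)$ be a submersion which is finite on $X$. The {\em polar curve} $\Gamma$ is the closure of the critical locus of $\pi|_{X\setminus\{0\}}$. Take the minimal resolution of $X$ on which the exceptional curve and the strict transform of $\Gamma$ form a normal crossing divisor with smooth components. We denote its dual graph by $G(X,\pi)$. The vertices are weighted by genus and self-intersection. There is an edge for each intersection point of two exceptional components, and an arrow for each branch of $\Gamma$.

The next lemma is the classical application of Jung's method to families.

\begin{lema}\label{jung}
Let $X_t$ be a Zariski equisingular family of isolated surface singularities, with first projection $(x,t)\mapsto(\pi_t(x),t)$ near $t=0$. Then $G(X_t,\pi_t)$ is independent of $t$ for small $t$.
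\end{lema}
\begin{proof}
The discriminant $\Delta$ is an equisingular family of plane curves. By~\cite{Z65}, a sequence of blow-ups of sections turns it into a divisor with relative normal crossings. Pull back the covering which is unramified outside $\Delta$, and extend it to a normal branched covering of the blown-up space.

Near any point this extension is determined by a covering of $(D^*)^k\times D^{2-k}\times T$, where $D$ is a disc and $T$ a polydisc of parameters. So it is locally the product of $T$ with a smooth surface or a cyclic quotient singularity. The Hirzebruch--Jung resolutions therefore give a simultaneous resolution of the surfaces $X_t$. On it the preimage of $\Delta$ has relative normal crossings, and the ramification index along each component is constant. In particular the preimage of $(0,t)$ is connected, as it is for $t=0$.

The strict transform of the polar curve consists of the non-compact components with ramification index greater than one. We thus have resolutions of the pairs $(X_t,\Gamma_t)$ with a constant dual graph. The graph $G(X_t,\pi_t)$ is obtained from it by blowing down, which is a combinatorial operation.
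\end{proof}

\subsection{A class of superisolated singularities}
Let $X=\{\phi_d+\phi_{d+1}+\dots=0\}$ have multiplicity $d\geq2$, where $\phi_k$ is homogeneous of degree $k$. Let $C=\{\phi_d=0\}\subset\PP^2$, and let $\tilde X$ be the blow-up of $X$ at the origin. The germ is {\em superisolated}~\cite{Lu} if $\tilde X$ is smooth, that is, if $\phi_{d+1}$ does not vanish at any singular point of $C$. In that case $\tilde X$ is the minimal resolution of $X$, and $C$ is its exceptional curve.

We use three known formulas. If $h$ is the monodromy of $X$, then its Lefschetz numbers satisfy~\cite{AC2}
\begin{equation}\label{acampo}
\Lambda(h^d)=d\,\chi(\PP^2\setminus C).
\end{equation}
For any reduced plane curve $C'$ of degree $e$,
\begin{equation}\label{euler}
\chi(\PP^2\setminus C')=e^2-3e+3-\sum_p\mu(C',p).
\end{equation}
If $X$ has an isolated singularity and $C$ is reduced, then~\cite{Me}
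\begin{equation}\label{melle}
\mu(X)=(d-1)^3+\sum_p\mu(C,p)+\sum_p\mu(\tilde X,p).
\end{equation}

\begin{definition}
Fix $d\geq26$. We denote by $\calS$ the class of superisolated singularities of multiplicity $d$ for which $C$ has exactly one singular point $p$, and $(C,p)$ consists of three ordinary cusps with pairwise intersection multiplicity $7$.
\end{definition}

Such a point has $\delta=24$ and $\mu=46$. The curve $C$ is irreducible: otherwise it would split into two curves with intersection number at least $d-1>24$ at $p$. Its genus is $(d-1)(d-2)/2-24>0$.

\begin{lema}\label{closed}
If one member of a Zariski equisingular family over a connected base belongs to $\calS$, then all of them do.
\end{lema}
\begin{proof}
Let $X\in\calS$ and $X'$ be two members. They have the same embedded topological type~\cite{Va} and the same multiplicity~\cite{Z75}. Smoothness of a point and the monodromy are invariants of the embedded topological type~\cite{AC1,Le}. So $X'$ has an isolated singularity, with the same Milnor number and Lefschetz numbers as $X$.

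Let $C'$ be the projectivised tangent cone of $X'$. By~(\ref{acampo}) and~(\ref{euler}),
\[\chi(\PP^2\setminus C')=d^2-3d-43 .\]
If $C'$ were not reduced, its support would have degree at most $d-1$. Then~(\ref{euler}) would give $\chi(\PP^2\setminus C')\leq d^2-5d+7$, which is impossible for $d\geq26$. So $C'$ is reduced, and its Milnor numbers add up to $46$. By~(\ref{melle}), $X'$ is superisolated.

By Lemma~\ref{jung}, $X$ and $X'$ have the same resolution graph. By blowing down, this graph determines the number and the topological types of the singular points of the exceptional curve of the minimal resolution. Hence $X'\in\calS$.
\end{proof}

\subsection{An invariant which does not depend on the projection}
Let $X\in\calS$. Choose linear coordinates $x_1,x_2,x_3$ with $p=[0:0:1]$, and use the chart
\[(x_1,x_2,x_3)=(ux,uy,u)\]
of the blow-up. The three cusps have a common tangent, which we take to be $y=0$. Their intersection multiplicities show that they have parametrisations
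\[x=\sigma^2,\qquad y=a\sigma^3+c_i\sigma^4+\cdots\qquad(i=1,2,3),\]
with a common $a\neq0$ and distinct $c_1,c_2,c_3$. Put
\[P(s):=(s-c_1)(s-c_2)(s-c_3),\]
and let $N(X)\in\{1,2\}$ be the number of distinct roots of $P'$.

Near $p$ the surface $\tilde X$ has equation $g(x,y)+u\cdot(\text{unit})=0$, where $g=\phi_d(x,y,1)$. So $(x,y)$ are coordinates on $\tilde X$, and there $u$ is a unit times $g$.

After three point blow-ups the branches of $C$ become smooth. They pass through one point of the last exceptional curve, at which $\sigma$ and $y/\sigma^3-a$ are local coordinates. Blowing up this point produces a rational curve $E$, and completes the minimal normal crossing resolution of $X$. The formulas
\begin{equation}\label{chart}
x=\sigma^2,\qquad y=a\sigma^3+s\sigma^4
\end{equation}
define coordinates $(\sigma,s)$ along $E\setminus\{s=\infty\}$, in which $E=\{\sigma=0\}$. The curve $E$ meets the strict transform of $C$ at $s=c_1,c_2,c_3$, and meets the previous exceptional curve at $s=\infty$.

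The following computation is modelled on the Kuo--Lu lemma for polar curves in the plane~\cite{KL}. The point is that it applies to every projection of $\CC^3$.

\begin{prop}\label{valence}
Let $X\in\calS$, and let $\pi:(\CC^3,0)\to(\CC^2,0)$ be any submersion which is finite on $X$. The strict transform of the polar curve meets $E\setminus\{\infty\}$ exactly at the roots of $P'$. Consequently $N(X)$ is determined by the graph $G(X,\pi)$.
\end{prop}
\begin{proof}
The pull-back by $\pi$ of the area form of $\CC^2$ is
\[\Omega=A_1\,dx_2\wedge dx_3+A_2\,dx_3\wedge dx_1+A_3\,dx_1\wedge dx_2,\]
where $A_1,A_2,A_3$ do not all vanish at the origin. Outside the origin, the polar curve is the zero set of $\Omega|_X$. In our chart,
\begin{equation}\label{omega}
\frac{\Omega}{u}=du\wedge\eta+A_3\,u\,dx\wedge dy,\qquad \eta:=A_2\,dx-A_1\,dy+A_3\,(x\,dy-y\,dx).
\end{equation}

We express everything in the frame $d\sigma/\sigma$, $ds$, and write $O(\sigma)$ for terms whose coefficients are divisible by $\sigma$. The Weierstrass equation of the $i$-th cusp becomes $\sigma^7\big(2a(s-c_i)+O(\sigma)\big)$. Hence, for some $\kappa\neq0$,
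\[u=\kappa\,\sigma^{21}\big(P(s)+O(\sigma)\big),\qquad du=\kappa\,\sigma^{21}\Big(21P(s)\frac{d\sigma}\sigma+P'(s)\,ds+O(\sigma)\Big).\]
From~(\ref{chart}) we obtain
\begin{align*}
dx&=2\sigma^2\,\frac{d\sigma}\sigma, & dy&=\sigma^3\Big(3a\,\frac{d\sigma}\sigma+O(\sigma)\Big),\\
x\,dy-y\,dx&=\sigma^5\Big(a\,\frac{d\sigma}\sigma+O(\sigma)\Big), & dx\wedge dy&=2\sigma^6\,\frac{d\sigma}\sigma\wedge ds.
\end{align*}
Each $A_i-A_i(0)$ is divisible by $u$, and hence by $\sigma^{21}$. The orders $2,3,5$ are distinct, so the leading terms of $\eta$ cannot cancel. Thus
\[\eta=\sigma^k\Big(b\,\frac{d\sigma}\sigma+O(\sigma)\Big),\qquad b\neq0,\quad k\in\{2,3,5\}.\]
The term $A_3\,u\,dx\wedge dy$ in~(\ref{omega}) has order at least $27>21+k$. Therefore
\[\frac\Omega u=\kappa b\,\sigma^{21+k}\big(P'(s)+O(\sigma)\big)\,ds\wedge\frac{d\sigma}\sigma .\]
The zeros of $u$ and of $\sigma$ are exceptional, and $P$ and $P'$ have no common root. This proves the first assertion.

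In particular the polar curve avoids the three points $s=c_i$. So $G(X,\pi)$ has exactly one triple edge. It joins the vertex of $C$, which has positive genus, to that of $E$, which is rational. The edges and arrows at the vertex of $E$ correspond to $c_1,c_2,c_3$, to $\infty$, and to the distinct roots of $P'$. Their number is $4+N(X)$.
\end{proof}

It follows that $N(X)$ is an analytic invariant of $X$.

\subsection{The family}
Let $\omega=e^{2\pi i/3}$ and $(c_1,c_2,c_3)=(1+t,\omega,\omega^2)$. For a general binary form $H$ of degree $d$, define
\[f_t=x_3^{d-12}\prod_{i=1}^3\big((x_2x_3-c_ix_1^2)^2-x_1^3x_3\big)+H(x_1,x_2)+x_3^{d+1},\]
and let $X_t=\{f_t=0\}$.

\begin{theo}\label{chain}
The family $X_t$ is $\mu^*$-constant near $t=0$. For small $t\neq0$, the germs $X_0$ and $X_t$ are not connected by a chain of Zariski equisingular families.
\end{theo}
\begin{proof}
The tangent cone $C_t$ has the local equation
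\[\prod_{i=1}^3\big((y-c_ix^2)^2-x^3\big)+H(x,y)\]
at $p=[0:0:1]$. The product defines the three cusps $x=\sigma^2$, $y=\sigma^3+c_i\sigma^4$. It vanishes to orders $6,9,18,21$ along the four exceptional curves of their embedded resolution, whereas $H$ vanishes to order at least $d\geq26$ along each of them. So the strict transform of $C_t$ meets the exceptional locus only at the points $s=c_i$ of $E$, and does so transversely. Thus $(C_t,p)$ has the type required in the definition of $\calS$, and its polynomial $P$ is $\prod(s-c_i)$.

As $H$ varies, the only base point of the curves $C_0$ is $p$. By Bertini's theorem $C_0$ is smooth outside $p$. Since $\mu(C_t,p)=46$ is constant, the same holds for $C_t$ when $t$ is small. The term $x_3^{d+1}$ does not vanish at $p$. Hence $X_t\in\calS$. By~(\ref{melle}), and because $C_t$ is reduced,
\[\mu^*(f_t)=\big((d-1)^3+46,\ (d-1)^2,\ d-1\big).\]

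We have $P'(s)=3s^2-2ts-t$, whose discriminant is $4t(t+3)$. So $N(X_0)=1$, and $N(X_t)=2$ for small $t\neq0$.

By Lemma~\ref{closed}, a chain of Zariski equisingular families which starts at $X_0$ stays in $\calS$. By Lemma~\ref{jung} and Proposition~\ref{valence}, $N$ is locally constant in each family of the chain, whichever projections are used. Hence the chain cannot reach $X_t$.
\end{proof}

We leave two natural strengthenings open.

\begin{problem}
Does Theorem B hold in $\CC^n$ for every $n\geq4$? Does Theorem C remain true for some family if the hypersurfaces $H_t$ are allowed to be singular, with $\mu$ the Milnor number of the complete intersection $\{f_t=0\}\cap H_t$?
\end{problem}

\end{document}
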